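\documentclass[11pt,leqno]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\T}{\mathcal T}
\newcommand{\M}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\TT}{\mathbb T}
\newcommand{\YY}{\mathbb Y}
\newcommand{\R}{\mathbb R}
\newcommand{\bA}{\mathbf A}
\newcommand{\bb}{\mathbf b}
\newcommand{\bg}{\mathbf g}
\newcommand{\bp}{\mathbf p}
\newcommand{\bq}{\mathbf q}
\newcommand{\br}{\mathbf r}
\newcommand{\bw}{\mathbf w}
\newcommand{\bz}{\mathbf z}
\newcommand{\brho}{\boldsymbol\rho}
\newcommand{\bpsi}{\boldsymbol\psi}
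\newcommand{\bxi}{\boldsymbol\xi}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Dv}{Div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\osc}{osc}

\title{Instance optimality of an adaptive mixed finite element method for general second order linear elliptic problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The adaptive mixed finite element method with bulk (D\"orfler) marking is shown to be instance optimal for non-symmetric and indefinite second order linear elliptic problems. Up to fixed factors in error and cardinality, no mesh obtained by bisection is better than the adaptive one. The result holds for every bulk parameter in $(0,1)$, every initial triangulation, and Raviart--Thomas and Brezzi--Douglas--Marini elements of any degree, on polyhedral Lipschitz domains of any dimension and topology. On all but a bounded number of levels, the discrete solution exists and attains the optimal total error. This number and all other constants are independent of the right-hand side. The proof combines an estimate that confines the influence of the lower-order terms to large elements, a concentration property of the estimator, and a counting argument that compares each mesh with two refinements at once.
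\end{abstract}

\section{Introduction}
Let $\Omega\subset\R^d$, $d\ge2$, be a bounded polyhedral Lipschitz domain with a conforming simplicial triangulation $\T_0$. For $f\in L^2(\Omega)$, consider the problem
\begin{equation}\label{pde}
\mathcal Lu:=-\dv(\bA\nabla u+u\bb)+\gamma u=f\quad\text{in }\Omega,\qquad u=0\quad\text{on }\partial\Omega .
\end{equation}
Throughout, $\bA$ is symmetric and uniformly positive definite, $\bA$ and $\bb$ are Lipschitz continuous inside each element of $\T_0$, and $\gamma\in L^\infty(\Omega)$. The operator $\mathcal L:H^1_0(\Omega)\to H^{-1}(\Omega)$ is assumed to be injective. It is then an isomorphism by the Fredholm alternative.

Introduce the flux $\bp=-(\bA\nabla u+u\bb)$, put $X=(\bp,u)$, and write
\[
\bg(Y):=\bA^{-1}(\bq+v\bb)\qquad\text{for a pair }Y=(\bq,v).
\]
Then $\bg(X)=-\nabla u$, and $X\in H(\dv,\Omega)\times L^2(\Omega)$ solves the mixed problem
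\begin{equation}\label{mixed}
(\bg(X),\bq)-(\dv\bq,u)=0,\qquad(\dv\bp+\gamma u,v)=(f,v)
\end{equation}
for all $\bq\in H(\dv,\Omega)$ and $v\in L^2(\Omega)$.

Optimal algebraic rates for adaptive methods with the bulk marking of \cite{Dor} go back to \cite{BDD,St07,CKNS}, and the arguments are axiomatized in \cite{CFPP}. For the mixed Poisson problem, see \cite{CHX,HY}. Mixed discretizations of \eqref{pde} are stable on sufficiently fine meshes \cite{CDNP,CNP}. Dond, Nataraj and Pani \cite{DNP} obtained contraction and optimal rates for an adaptive mixed finite element method (AMFEM) for \eqref{pde}. They use lowest-order Raviart--Thomas elements on simply connected planar domains, and they need a fine initial mesh and small marking parameters. Carstensen, Dond and Rabus \cite{CDR} treated the flux error in $H(\dv)$. Carstensen and Ma \cite{CM} proved optimal rates in the $L^2$ norms in three dimensions, for elements of any order and piecewise Lipschitz coefficients. Their theorem also requires a fine initial mesh and a small bulk parameter.

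For conforming elements these two restrictions have been addressed separately. Bespalov, Haberl and Praetorius \cite{BHP} admit coarse initial meshes and obtain asymptotic results, under a stability hypothesis on the limit space that they enforce by additional marking. Diening and Storn \cite{DS} recently proved optimal rates for the Poisson problem for every bulk parameter below one. This does not follow from the axioms alone \cite{DK}.

All these results concern algebraic rates. The stronger property of \emph{instance optimality} compares the adaptive mesh directly with every admissible mesh of comparable size. It is known in two dimensions for a modified maximum marking \cite{DKS,KS,IP}; see \cite{Li} for rates under standard maximum marking. We know of no instance optimality theorem for bulk marking, even for the conforming Poisson problem.

The contributions of this paper are as follows.
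\begin{itemize}
\item The AMFEM is instance optimal for every bulk parameter $\theta\in(0,1)$. With the total error $\cE$ of \eqref{total}, the adaptive meshes $\T_\ell$ satisfy, for every admissible $\T$,
\[
C_1(\#\T-\#\T_0)\le\#\T_\ell-\#\T_0\quad\Longrightarrow\quad\cE(\T_\ell)\le C_2\,\cE(\T).
\]
\item No fine initial mesh, discrete stability hypothesis or additional marking is needed. If a discrete problem is singular, one largest element is marked. The total error decays geometrically from the first level on. On all but at most $n_0$ levels the discrete solution exists, and its error and estimator are bounded by a multiple of $\cE(\T_\ell)$.
\item The constants, including $n_0$, do not depend on $f$. The dimension, the topology of $\Omega$ and the polynomial degree are arbitrary.
\item The separate marking of \cite{DNP} is covered for all $\theta_A,\theta_B\in(0,1)$ and $\kappa>0$. Neither the value $\theta=1$ nor the choice $n_0=0$ is possible in general.
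\end{itemize}

Section 2 describes the algorithm. Section 3 contains the auxiliary estimates. Linear convergence and instance optimality are proved in Section 4. Section 5 gives examples and observations, and Appendix I records the order in which the constants are chosen.

The notation $a\lesssim b$ stands for $a\le Cb$, where $C$ may depend on $\Omega$, $\T_0$, the coefficients, the polynomial degree and, in Sections 4 and 5, the parameters of the algorithm. It never depends on $f$ or on the refined mesh. Two-sided bounds are written $a\approx b$. The $L^2$ norms over $\Omega$ and over a set $D$, also of vectors and pairs, are $\norm\cdot$ and $\norm\cdot_D$, and $\norm\cdot_1$ is the $H^1(\Omega)$ norm.

\section{AMFEM algorithm}
Meshes are refined by newest vertex bisection in $d$ dimensions. We use the initialization of \cite{DGS}, which exists for every $\T_0$, or any initialization that satisfies the matching condition of \cite{St08}. Let $\TT$ be the set of conforming refinements of $\T_0$. The following facts are known \cite{BDD,St08,CKNS,DGS}.
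\begin{enumerate}
\item[(R1)] The meshes in $\TT$ are uniformly shape regular. Each is the set of leaves of a finite subforest of one fixed binary forest with roots $\T_0$, and a bisection halves the volume. Thus $\#\T-\#\T_0$ is the number of simplices bisected in passing from $\T_0$ to $\T$.
\item[(R2)] The union of the subforests of $\T,\T'\in\TT$ defines a mesh $\T\oplus\T'\in\TT$, the overlay.
\item[(R3)] If each $\T_{j+1}$ is the coarsest refinement of $\T_j$ in $\TT$ in which the elements of $\M_j\subset\T_j$ are bisected, then $\#\T_\ell-\#\T_0\lesssim\sum_{j<\ell}\#\M_j$.
\end{enumerate}
Put $h_T=|T|^{1/d}$, and let $h=h_\T$ be the corresponding piecewise constant function. For $\cR\subset\T$, let $N(\cR)$ be the set of elements that intersect an element of $\cR$, and let $N^2(\cR)=N(N(\cR))$. Then $\#N(\cR)\lesssim\#\cR$. In norms, a set of elements is identified with its union. For elementwise quantities $a(T)\ge0$, write $a(\cR)^2=\sum_{T\in\cR}a(T)^2$. The jump across a face $F$ is $[\,\cdot\,]$, and on boundary faces it is the trace. Its tangential part is $[\,\cdot\,]_{\rm t}$. Finally, $\curl\bg=(\partial_ig_j-\partial_jg_i)_{i,j}$.

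Fix $k\ge0$. Let $M(\T)$ consist of all vector fields that belong on each element to $RT_k=P_k^d+xP_k$ (Raviart--Thomas case) or to $P_{k+1}^d$ (Brezzi--Douglas--Marini case), without any continuity requirement. Set
\[
\Sigma(\T)=M(\T)\cap H(\dv,\Omega),\quad Z(\T)=\{\bq\in\Sigma(\T):\dv\bq=0\},\quad\YY(\T)=M(\T)\times P_k(\T),
\]
where $P_k(\T)$ denotes the piecewise polynomials of degree at most $k$. The symbol $\Pi=\Pi_\T$ denotes the elementwise $L^2$ projection onto $M(\T)$, $P_k(\T)$ or $\YY(\T)$, according to its argument. See \cite{BBF} for the standard properties of these elements.

\subsection{Algorithm}
Each level $\ell=0,1,2,\dots$ consists of the four steps below. The subscript $\T_\ell$ is shortened to $\ell$.

\medskip\noindent
SOLVE. On $\T=\T_\ell$, seek $X_\T=(\bp_\T,u_\T)\in\Sigma(\T)\times P_k(\T)$ with
\begin{equation}\label{discrete}
(\bg(X_\T),\bq)-(\dv\bq,u_\T)=0,\qquad(\dv\bp_\T+\gamma u_\T,v)=(f,v)
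\end{equation}
for all $\bq\in\Sigma(\T)$ and $v\in P_k(\T)$. If this linear system is singular, let $\M_\ell$ consist of one element of largest volume and go to REFINE.

\medskip\noindent
ESTIMATE. For $Y=(\bq,v)\in\YY(\T)$ and $T\in\T$, define
\begin{equation}\label{eta}
\begin{split}
\eta_\T(Y;T)^2={}&h_T^2\norm{\curl\bg(Y)}_T^2+h_T\sum_{F\subset\partial T}\norm{[\bg(Y)]_{\rm t}}_F^2+h_T^2\norm{\bg(Y)+\nabla v}_T^2\\
&+h_T^2\norm{f-\gamma v-\dv\bq}_T^2+\sigma h_T^2\norm{\dv\bq}_T^2 .
\end{split}
\end{equation}
The choice $\sigma=0$ gives the usual residual estimator. The choice $\sigma=1$ is allowed in order to include the estimator of \cite{DNP}. Write $\eta_\T(Y)=\eta_\T(Y;\T)$ and $\eta_\T=\eta_\T(X_\T)$. This step computes $\eta_\ell(X_\ell;T)$ for all $T\in\T_\ell$.

\medskip\noindent
MARK. Given arbitrary fixed $0<\theta\le\theta'<1$ and $C_{\rm mark}\ge1$, choose $\M_\ell\subset\T_\ell$ with
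\begin{equation}\label{mark}
\theta\eta_\ell^2\le\eta_\ell(X_\ell;\M_\ell)^2,\qquad
\#\M_\ell\le C_{\rm mark}\min\{\#\cS:\ \cS\subset\T_\ell,\ \theta'\eta_\ell^2\le\eta_\ell(X_\ell;\cS)^2\}.
\end{equation}
Bulk marking with minimal cardinality is the case $\theta'=\theta$, $C_{\rm mark}=1$.

\medskip\noindent
REFINE. Bisect the marked elements and restore conformity to obtain $\T_{\ell+1}$. The analysis uses only $\M_\ell\subset\T_\ell\setminus\T_{\ell+1}$ and the bound in (R3). A bounded number of bisections per marked element is therefore allowed.

\medskip
The quality of a mesh is measured by the \emph{total error}
\begin{equation}\label{total}
\cE(\T)^2:=\min_{Y\in\YY(\T)}\big(\norm{X-Y}^2+\eta_\T(Y)^2\big),\qquad\cE_\ell:=\cE(\T_\ell).
\end{equation}
It is defined whether or not \eqref{discrete} is solvable. Lemma \ref{eff} shows that it is equivalent to the best possible sum of error and oscillation on $\T$.

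\section{Auxiliary results}
This section first treats the estimator, then an auxiliary approximation of $X$ that exists on every mesh, and finally the distribution of the estimator over the elements.

Let $\eta^0_\T$ be the seminorm obtained from \eqref{eta} by setting $f=0$. Trace and inverse inequalities give, for $Y,Y'\in\YY(\T)$,
\begin{equation}\label{stab}
|\eta_\T(Y;T)-\eta_\T(Y';T)|\le\eta^0_\T(Y-Y';T)\lesssim\norm{Y-Y'}_{N(T)} .
\end{equation}
If $\T'$ refines $\T$ and $Y\in\YY(\T)$, then $\bg(Y)$ does not jump across new faces inside elements of $\T$. Hence, as in \cite{CKNS},
\begin{equation}\label{red}
\eta_{\T'}(Y)^2\le\eta_\T(Y)^2-(1-2^{-1/d})\,\eta_\T(Y;\T\setminus\T')^2 .
\end{equation}
In particular $\cE(\T')\le\cE(\T)$. The local version of the total error is
\[
E_\T(T)^2:=\norm{X-\Pi X}_T^2+\eta_\T(\Pi X;T)^2 .
\]
Since $\norm{\Pi X-Y}\le\norm{X-Y}$ for $Y\in\YY(\T)$, \eqref{stab} gives the first of the relations
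\begin{equation}\label{Eloc}
E_\T(\T)\approx\cE(\T),\qquad h_T\norm{(1-\Pi)\dv\bp}_T\lesssim E_\T(T).
\end{equation}
The second follows by applying $1-\Pi$ to $\dv\bp-\dv\Pi\bp=(f-\gamma\Pi u-\dv\Pi\bp)-\gamma(u-\Pi u)$ on $T$.

The next theorem needs no assumption on the mesh-size. Its first step follows the approach of \cite{C97}.

\begin{theorem}[A posteriori error estimate]\label{rel}
For every $\T\in\TT$ and every solution $X_\T$ of \eqref{discrete},
\[
\norm{X-X_\T}+\cE(\T)\lesssim\eta_\T .
\]
\end{theorem}

\begin{proof}
{\em Step 1.} Put $\bg=\bg(X_\T)$ and $\Lambda(\bq)=(\bg,\bq)-(\dv\bq,u_\T)$. This functional vanishes on $\Sigma(\T)$. Extend a given $\bq\in H(\dv,\Omega)$ boundedly to $H(\dv,\R^d)$, and define
\[
\bpsi=(1-\Delta)^{-1}\bq,\qquad\bz=\bpsi-\nabla\dv\bpsi,\qquad\beta_{ij}=\partial_i\psi_j-\partial_j\psi_i .
\]
Then $\bq=\bz+\Dv\beta$, where $\Dv$ acts on rows. Both $\bpsi$ and $\dv\bpsi$ lie in $H^2(\R^d)$, so $\norm\bz_1+\norm\beta_1\lesssim\norm\bq_{H(\dv)}$.

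Let $\bz_\T$ be the canonical $RT_k$ interpolant of $\bz$. Then $\dv(\bz-\bz_\T)$ is orthogonal to $u_\T$, and $\bz-\bz_\T$ is orthogonal to $\nabla u_\T$ on each element. Therefore
\[
|\Lambda(\bz)|=\Big|\sum_T(\bg+\nabla u_\T,\bz-\bz_\T)_T\Big|\lesssim\eta_\T\norm\bz_1 .
\]
Let $\beta_\T$ be the entrywise Cl\'ement interpolant of $\beta$. It is skew-symmetric, continuous and piecewise affine, so $\Dv\beta_\T\in Z(\T)$. With $\tilde\beta=\beta-\beta_\T$ and the outer normal $n$,
\begin{equation}\label{ibp}
\Lambda(\Dv\beta)=(\bg,\Dv\tilde\beta)=\sum_T\sum_{i,j}\Big(\int_{\partial T}g_in_j\tilde\beta_{ij}-\int_T\partial_jg_i\,\tilde\beta_{ij}\Big).
\end{equation}
By skew-symmetry only $\curl\bg$ and $[\bg]_{\rm t}$ contribute. The Cl\'ement estimates give $|\Lambda(\Dv\beta)|\lesssim\eta_\T\norm\beta_1$. Altogether, $|\Lambda(\bq)|\lesssim\eta_\T\norm\bq_{H(\dv)}$.

{\em Step 2.} By the Riesz representation theorem, $\Lambda(\bq)=(\brho,\bq)+(\zeta,\dv\bq)$ with $\norm\brho+\norm\zeta\lesssim\eta_\T$. This identity says that $w=u_\T+\zeta$ belongs to $H^1_0(\Omega)$ and $\nabla w=\brho-\bg$. For $z=u-w$ it follows that
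\[
u-u_\T=z+\zeta,\qquad\bp-\bp_\T=-(\bA\nabla z+z\bb)-\bA\brho-\zeta\bb .
\]
Hence $\mathcal Lz=r+\dv(\bA\brho+\zeta\bb)-\gamma\zeta$ with $r=f-\gamma u_\T-\dv\bp_\T$. The function $r$ has mean zero on each element, so $\norm r_{H^{-1}}\lesssim\norm{hr}\le\eta_\T$. Thus $\norm z_1\lesssim\eta_\T$, which bounds $X-X_\T$. The choice $Y=X_\T$ in \eqref{total} bounds $\cE(\T)$.
\end{proof}

Define $\osc_\T(Y)\le\eta_\T(Y)$ as in \eqref{eta}, but with each of the first four residuals replaced by its $L^2$ distance from the polynomials of degree at most $k+1$ on $T$ or $F$. The following standard lemma serves only to interpret $\cE$.

\begin{lemma}[Efficiency]\label{eff}
For all $Y\in\YY(\T)$, $\eta_\T(Y)\lesssim\norm{X-Y}+\osc_\T(Y)$. Consequently,
\[
\cE(\T)\approx\min_{Y\in\YY(\T)}\big(\norm{X-Y}+\osc_\T(Y)\big).
\]
\end{lemma}

\begin{proof}
Let $Y=(\bq,v)$. On each element,
\[
\bg(Y)+\nabla v=\bg(Y-X)+\nabla(v-u),\qquad f-\gamma v-\dv\bq=\gamma(u-v)+\dv(\bp-\bq).
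\]
Since $u\in H^1_0(\Omega)$, every skew-symmetric $H^1$ field $\beta$ satisfies $(\bg(Y),\Dv\beta)=(\bg(Y-X),\Dv\beta)$. As in \eqref{ibp}, the left-hand side pairs $\beta$ with the curl and jump residuals. Test each of these identities with the polynomial part of the residual times an element bubble or, for the jump, a face bubble. Integration by parts and inverse estimates give the bound; see \cite{Verf}.
\end{proof}

The next lemma compares a mesh with two refinements simultaneously. It plays a role similar to that of the lower diamond estimate in \cite{DKS}.

\begin{lemma}[Two refinements]\label{two}
Let $\T',\T''\in\TT$ refine $\T$, and let $\cR=\T\setminus(\T'\cup\T'')$ be the set of elements that are bisected in both. Then
\[
E_\T(\T\setminus N(\cR))\lesssim\cE(\T')+\cE(\T'').
\]
\end{lemma}

\begin{proof}
Put $a(T)=\norm{X-\Pi_\T X}_T$. An element $T\in\T\setminus\cR$ belongs to $\T'$ or $\T''$, so $a(T)\le E_{\T'}(T)$ or $a(T)\le E_{\T''}(T)$. By \eqref{Eloc}, $a(\T\setminus\cR)\lesssim\cE(\T')+\cE(\T'')$.

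Now let $T\in\T\setminus N(\cR)$, say $T\in\T'$. Apply \eqref{stab} on $\T'$ and use $\Pi_{\T'}X-\Pi_\T X=\Pi_{\T'}(X-\Pi_\T X)$. This gives
\[
\eta_\T(\Pi_\T X;T)=\eta_{\T'}(\Pi_\T X;T)\le E_{\T'}(T)+C\,a(N(T)),
\]
with $N(T)$ taken in $\T$. Since $N(T)\subset\T\setminus\cR$, summation of the squares proves the lemma.
\end{proof}

The following estimate is of the type proved in \cite{EGSV} for Raviart--Thomas elements in two and three dimensions. For fixed degree it has a short proof in any dimension.

\begin{lemma}[Commuting interpolation]\label{interp}
For each $\bq\in H(\dv,\Omega)$ there is $I\bq=I_\T\bq\in\Sigma(\T)$ with $\dv I\bq=\Pi\dv\bq$ and
\[
\norm{\bq-I\bq}_T\lesssim\alpha(N^2(T)),\qquad\text{where }\ \alpha(T):=\norm{\bq-\Pi\bq}_T+h_T\norm{(1-\Pi)\dv\bq}_T .
\]
\end{lemma}

\begin{proof}
Test $\dv(\bq-\Pi\bq)$ on $T$ with its $L^2$ projection onto $P_k$ times the element bubble. This yields
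\begin{equation}\label{divloc}
h_T\norm{\dv(\bq-\Pi\bq)}_T\lesssim\alpha(T).
\end{equation}
Let $F=T\cap T'$ be an interior face and $j=[\Pi\bq]\cdot n_F$. Let $\phi\in H^1_0(T\cup T')$ be a face bubble times an extension of $j$, with $\norm\phi+h_T\norm{\nabla\phi}\lesssim h_T^{1/2}\norm j_F$. Since $\bq\in H(\dv,\Omega)$,
\[
\norm j_F^2\lesssim\int_Fj\phi=\pm\sum_{K\in\{T,T'\}}\big((\dv(\bq-\Pi\bq),\phi)_K+(\bq-\Pi\bq,\nabla\phi)_K\big).
\]
Hence $h_T^{1/2}\norm j_F\lesssim\alpha(T)+\alpha(T')$. Remove each normal jump by changing the face degrees of freedom on one side. The result is $\bq_1\in\Sigma(\T)$ such that $\bw=\bq-\bq_1$ satisfies
\[
\norm\bw_T+h_T\norm{\dv\bw}_T\lesssim\alpha(N(T)).
\]

For a vertex $z$ with hat function $\varphi_z$ and star $\omega_z$, put $r_z=\Pi\dv(\varphi_z\bw)$. Its integral vanishes if $z$ is an interior vertex. Because $\Omega$ is Lipschitz, the elements of $\omega_z$ are connected through faces, and one of them has a face on $\partial\Omega$ if $z\in\partial\Omega$. Match the element means of $r_z$ by lowest-order face functions along a spanning tree of $\omega_z$, rooted at that boundary face if $z\in\partial\Omega$. Match the remainder by elementwise $RT_k$ fields with zero normal trace. This gives $\bw_z\in\Sigma(\T)$, supported in $\omega_z$, with $\dv\bw_z=r_z$ and
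\[
\norm{\bw_z}\lesssim\norm{hr_z}\lesssim\norm\bw_{\omega_z}+\norm{h\dv\bw}_{\omega_z}.
\]
Then $I\bq=\bq_1+\sum_z\bw_z$ has the stated properties.
\end{proof}

For $\br\in L^2(\Omega)^d$, define $G\br=G_\T\br\in Z(\T)$ by
\[
(\bA^{-1}G\br,\bq)=(\br,\bq)\qquad\text{for all }\bq\in Z(\T).
\]
These operators are uniformly bounded on $L^2$, and $G=G\Pi=\Pi G$. The \emph{reference pair} $\hat X_\T=(\hat\bp_\T,\Pi u)$ is defined on every mesh by
\[
\hat\bp_\T=I\bp+G\bA^{-1}\big(\bp-I\bp+(u-\Pi u)\bb\big).
\]
Since $\bg(X)=-\nabla u$ is orthogonal to divergence-free fields,
\begin{equation}\label{refprop}
\dv\hat\bp_\T=\Pi\dv\bp,\qquad(\bg(\hat X_\T),\bq)=0\quad\text{for all }\bq\in Z(\T).
\end{equation}
Lemma \ref{interp} and \eqref{Eloc} show that
\begin{equation}\label{refdata}
\hat\bp_\T-\Pi\bp=\br_1+G\br_2,\qquad\br_1,\br_2\in M(\T),\qquad\norm{\br_1}_T+\norm{\br_2}_T\lesssim E_\T(N^2(T)),
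\end{equation}
where $\br_1=I\bp-\Pi\bp$ and $\br_2=\Pi\bA^{-1}(\bp-I\bp+(u-\Pi u)\bb)$. With \eqref{stab}, this implies
\begin{equation}\label{refbest}
\norm{X-\hat X_\T}+\eta_\T(\hat X_\T)\lesssim\cE(\T).
\end{equation}

The next lemma adapts the argument of \cite{CHX} to the reference pairs.

\begin{lemma}[Quasi-orthogonality]\label{qo}
For any nested sequence $(\T_\ell)$ in $\TT$ and all $j\ge0$, $n\ge1$,
\[
\sum_{\ell=j}^{j+n-1}\norm{\hat X_{\ell+1}-\hat X_\ell}^2\lesssim n^{1/2}\,\cE_j^2 .
\]
\end{lemma}

\begin{proof}
Put $r_\ell=(\Pi_{\ell+1}-\Pi_\ell)\dv\bp$, $v_\ell=(\Pi_{\ell+1}-\Pi_\ell)u$ and $D_\ell^2=\norm{h_\ell r_\ell}^2+\norm{v_\ell}^2$. For $\ell\ge j$ we have $h_\ell\le h_j$. Orthogonality on each element of $\T_j$ and \eqref{Eloc} give
\[
\sum_{\ell\ge j}D_\ell^2\le\norm{h_j(1-\Pi_j)\dv\bp}^2+\norm{u-\Pi_ju}^2\lesssim\cE_j^2 .
\]
The function $r_\ell$ has mean zero on each element of $\T_\ell$. Elementwise Neumann problems produce a field in $H(\dv,\Omega)$ with divergence $r_\ell$ and norm $\lesssim\norm{h_\ell r_\ell}$. Applying $I_{\ell+1}$ to it gives $\bw_\ell\in\Sigma(\T_{\ell+1})$ with $\dv\bw_\ell=r_\ell$ and $\norm{\bw_\ell}\lesssim D_\ell$. By \eqref{refprop}, $\hat\bp_{\ell+1}-\hat\bp_\ell-\bw_\ell\in Z(\T_{\ell+1})$.

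Let $\bxi_\ell=\bA\bg(X-\hat X_\ell)$, and write $\langle\cdot,\cdot\rangle=(\bA^{-1}\cdot,\cdot)$ with norm $\norm\cdot_*$. Then $\norm{\bxi_\ell}\lesssim\cE_j$ for $\ell\ge j$. Moreover, $\bxi_{\ell+1}$ is orthogonal to $Z(\T_{\ell+1})$ in this product, and $\bxi_\ell-\bxi_{\ell+1}=\hat\bp_{\ell+1}-\hat\bp_\ell+v_\ell\bb$. Hence
\[
\norm{\bxi_\ell-\bxi_{\ell+1}}_*^2=\norm{\bxi_\ell}_*^2-\norm{\bxi_{\ell+1}}_*^2-2\langle\bxi_{\ell+1},\bw_\ell+v_\ell\bb\rangle
\le\norm{\bxi_\ell}_*^2-\norm{\bxi_{\ell+1}}_*^2+C\cE_jD_\ell .
\]
Sum over $n$ levels, and use $\sum D_\ell\lesssim n^{1/2}\cE_j$ and $\norm{\hat X_{\ell+1}-\hat X_\ell}\lesssim\norm{\bxi_\ell-\bxi_{\ell+1}}_*+D_\ell$.
\end{proof}

The remaining lemmas locate the bulk of the estimator. The idea of passing from fractional Sobolev bounds to $\ell^t$ bounds on the indicators, with $t<2$, and then to best $n$-term approximation is due to Diening and Storn \cite{DS}. They use the fractional stability of the Ritz projection. Here a weaker property of $G$ suffices, and it is obtained from alternating projections.

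Two exponents are used:
\[
t=t_0:=2-1/d\ \text{ with }\ \nu=0,\qquad\text{and}\qquad t=2\ \text{ with }\ \nu=1/4 .
\]
In both cases, polynomials $w$ of bounded degree satisfy
\begin{equation}\label{scale}
h_T^{-1/2}\norm w_{L^t(T)}^t\approx(h_T^{-\nu}\norm w_T)^t .
\end{equation}
Extend $v\in L^2(\Omega)$ by zero, and put
\[
J_D(v)=\int_D\int_D\frac{|v(x)-v(y)|^t}{|x-y|^{d+1/2}}\,dx\,dy,\qquad\norm v_{B_t}^t=\norm v_{L^t(\Omega)}^t+J_{\R^d}(v).
\]
This is the norm of $W^{1/(2t),t}(\R^d)$. Let $B_t$ be the space of all $v\in L^2(\Omega)$ for which it is finite.

For a bounded Lipschitz domain $D$ and $st<1$, extension by zero is bounded from $W^{s,t}(D)$ to $W^{s,t}(\R^d)$ \cite[\S1.4.4]{Gr}. Three consequences are used below. The space $H^1(\Omega)$ embeds into $B_t$. Multiplication by a function that is piecewise Lipschitz on $\T_0$ is bounded on $B_t$. Finally, by scaling,
\begin{equation}\label{zero}
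J_{\R^d}(1_Tv)\lesssim h_T^{-1/2}\norm v_{L^t(T)}^t+J_T(v).
\end{equation}

\begin{lemma}[Fractional norms]\label{frac}
The following hold for both exponents, uniformly in $\T\in\TT$.
\begin{enumerate}
\item[(a)] $\norm w_{B_t}^t\lesssim\sum_T(h_T^{-\nu}\norm w_T)^t$ for $w\in P_{k+1}(\T)$.
\item[(b)] The $L^2$ projections onto $M(\T)$, $P_k(\T)$ and $P_{k+1}(\T)$ are bounded on $B_t$.
\item[(c)] $\sum_T(h_T^{-\nu}\eta^0_\T(Y;T))^t\lesssim\norm Y_{B_t}^t$ for $Y\in\YY(\T)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For almost every $(x,y)$, at most two elements contribute to $v(x)-v(y)$. Therefore
\begin{equation}\label{disj}
J_{\R^d}(v)\le2^{t-1}\sum_TJ_{\R^d}(1_Tv).
\end{equation}
Part (a) follows from this, \eqref{zero}, an inverse estimate and \eqref{scale}.

Let $D$ be $T$, or the union of $T$ and a face neighbour, and let $\bar v_D$ be the mean of $v$ over $D$. Jensen's inequality gives
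\begin{equation}\label{jensen}
h_T^{-1/2}\norm{v-\bar v_D}_{L^t(D)}^t\lesssim J_D(v).
\end{equation}
Each projection $\pi$ in (b) is bounded on $L^t(T)$ and reproduces constants, so $v-\pi v=(1-\pi)(v-\bar v_T)$ on $T$. By \eqref{zero}, an inverse estimate and \eqref{jensen}, $J_{\R^d}(1_T(v-\pi v))\lesssim J_T(v)$. Now \eqref{disj} proves (b).

For a piecewise polynomial $w$ of degree at most $k+1$, put $\lambda_T(w)=h_T\norm{\nabla w}_T+h_T^{1/2}\norm{[w]}_{\partial T}$. We claim that
\begin{equation}\label{lambda}
\sum_T(h_T^{-\nu}\lambda_T(w))^t\lesssim J_{\R^d}(w).
\end{equation}
The gradient and the interior jumps are unchanged when a constant is subtracted on $D$. They are therefore controlled by inverse estimates, \eqref{scale} and \eqref{jensen}. If $T$ has a face on $\partial\Omega$, the exterior cone property gives $\int_{\R^d\setminus\Omega}|x-y|^{-d-1/2}dy\gtrsim h_T^{-1/2}$ for $x\in T$. Thus the sum of $h_T^{-1/2}\norm w_{L^t(T)}^t$ over such $T$ is $\lesssim J_{\R^d}(w)$, and this controls the boundary traces. The claim follows.

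Let $\bar\bg$ be the $L^2$ projection of $\bg=\bg(Y)$ onto $P_{k+1}(\T)^d$. By (b), $\norm{\bar\bg}_{B_t}\lesssim\norm Y_{B_t}$. Comparison with the polynomial obtained by freezing $\bA$ and $\bb$ on $T$ shows that
\[
\norm{\bg-\bar\bg}_T+h_T\norm{\nabla(\bg-\bar\bg)}_T\lesssim h_T\norm Y_T .
\]
With the trace inequality,
\[
\eta^0_\T(Y;T)\lesssim\lambda_T(\bar\bg)+\lambda_T(Y)+h_T\norm Y_{N(T)} .
\]
Apply \eqref{lambda} to the first two terms. By \eqref{scale} and $t>1/2$, the last term contributes at most $C\norm Y_{L^t(\Omega)}^t$. This proves (c).
\end{proof}

\begin{definition}[Tame families]
A uniformly bounded family $(S_i)$ of linear operators on $L^2(\Omega)^d$ is \emph{tame} if, for each $\varepsilon>0$, there are a constant $C_\varepsilon$ and splittings $S_i=S_i'+S_i''$ such that, for all $i$,
\[
\norm{S_i'}_{B_t\to B_t}\le C_\varepsilon\quad(t=t_0,\,2),\qquad\norm{S_i''}_{L^2\to L^2}\le\varepsilon .
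\]
\end{definition}

Sums and products of tame families are tame. So are their limits in the $L^2$ operator norm, provided the convergence is uniform in $i$. A single operator of finite rank is tame, since it is a norm limit of operators $v\mapsto\sum_m(v,\phi_m)\psi_m$ with $\phi_m,\psi_m\in C_c^\infty(\Omega)^d$.

\begin{lemma}[Tameness of the discrete solution operator]\label{tame}
The family $(G_\T)_{\T\in\TT}$ is tame.
\end{lemma}

\begin{proof}
We use a classical fact about alternating projections. Let $P_1,P_2$ be orthogonal projections, and let $P_0$ project onto the intersection of their ranges. Suppose that, for some $C\ge1$,
\begin{equation}\label{angle}
\norm{\bxi-P_0\bxi}\le C\norm{\bxi-P_1\bxi}\qquad\text{for all }\bxi\text{ in the range of }P_2 .
\end{equation}
Pythagoras' theorem gives $\norm{P_1(P_2-P_0)}^2\le1-C^{-2}$. Since $(P_1P_2)^n-P_0=(P_1(P_2-P_0))^n$, the powers $(P_1P_2)^n$ converge to $P_0$ in norm, at a rate that depends only on $C$.

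{\em Step 1. The projection $Q$ onto $Z=\{\bq\in L^2(\Omega)^d:\dv\bq=0\}$ is tame.} On $L^2(\R^d)^d$, let $P_1$ be multiplication by $1_\Omega$, and let $P_2$ be the projection onto curl-free fields. The entries of $P_2$ are products of Riesz transforms. So $P_2$ is bounded on $L^t(\R^d)^d$ and commutes with translations, and it is therefore bounded on $W^{1/(2t),t}(\R^d)^d$. It follows that $P_1P_2$ is bounded on $B_t$. The range $W$ of $P_0$ consists of the curl-free fields on $\R^d$ that vanish outside $\Omega$.

To verify \eqref{angle}, let $\bxi=\nabla v$ with $v\in H^1_{\rm loc}(\R^d)$, and fix an open ball $D\supset\overline\Omega$. The Lipschitz set $D\setminus\overline\Omega$ has finitely many components. Subtract from $v$ its mean on each component, and extend the result to $\tilde v\in H^1(D)$ with $\norm{\nabla\tilde v}_D\lesssim\norm\bxi_{D\setminus\Omega}$. The field $\nabla(v-\tilde v)$ vanishes on $D\setminus\overline\Omega$, so its extension by zero belongs to $W$. Its squared distance from $\bxi$ is
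\[
\norm{\nabla\tilde v}_\Omega^2+\norm\bxi_{\R^d\setminus\Omega}^2\lesssim\norm{\bxi-P_1\bxi}_{\R^d}^2 .
\]
Hence $P_0$, restricted to $L^2(\Omega)^d$, is tame.

A potential of a field in $W$ is constant on each component of $\R^d\setminus\overline\Omega$. If all these constants vanish, it belongs to $H^1_0(\Omega)$. Thus $\nabla H^1_0(\Omega)=Z^\perp$ has finite codimension in $W$, and $Q$ differs from $1-P_0$ by an operator of finite rank.

{\em Step 2. The orthogonal projections $Q_\T$ onto $Z(\T)$ are tame.} Take $P_1=\Pi_\T$ and $P_2=Q$, so that $P_0=Q_\T$. For $\bxi\in Z$, Lemma \ref{interp} gives $I\bxi\in Z(\T)$ and $\norm{\bxi-I\bxi}\lesssim\norm{\bxi-\Pi\bxi}$. So \eqref{angle} holds uniformly in $\T$, and $(\Pi_\T Q)^n\to Q_\T$ uniformly. Each power is a tame family by Step 1 and Lemma \ref{frac}(b).

{\em Step 3.} Choose $\tau>0$ with $\norm{1-\tau\bA^{-1}}_{L^2\to L^2}<1$. The equation $Q_\T\bA^{-1}G_\T=Q_\T$ gives
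\[
G_\T=\tau\sum_{n\ge0}\big(Q_\T(1-\tau\bA^{-1})\big)^nQ_\T .
\]
The series converges uniformly in $\T$, and its terms are tame.
\end{proof}

On a coarse mesh, $X_\T$ may be far from $\hat X_\T$. The next lemma shows that the estimator detects this difference essentially only on large elements. It is a local form of the perturbation arguments used for conforming methods on fine meshes, for instance in \cite{HZ}.

\begin{lemma}[Lower-order terms]\label{lot}
For each $\varepsilon\in(0,1)$ there is $h_\varepsilon>0$, independent of $f$, such that every $\T\in\TT$ and every solution $X_\T$ of \eqref{discrete} satisfy
\begin{equation}\label{lotest}
\eta^0_\T\big(X_\T-\hat X_\T;\{T\in\T:h_T\le h_\varepsilon\}\big)\le\varepsilon\,\eta_\T .
\end{equation}
Moreover, \eqref{discrete} is uniquely solvable if $h_T\le h_\varepsilon$ for all $T\in\T$.
\end{lemma}

\begin{proof}
Put $e=u-u_\T$ and $e_\T=\Pi e$. By \eqref{mixed}, \eqref{discrete}, Lemma \ref{interp} and Theorem \ref{rel}, every $\bq\in H(\dv,\Omega)$ satisfies
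\[
|(\dv\bq,e_\T)|=|(\dv I\bq,e)|=|(\bg(X-X_\T),I\bq)|\lesssim\eta_\T\big(\norm\bq+\norm{h\dv\bq}\big).
\]
By the Riesz theorem, $(\dv\bq,e_\T)=(\brho,\bq)+(\zeta,\dv\bq)$ with $\norm\brho+\norm{h^{-1}\zeta}\lesssim\eta_\T$. Thus $z=e_\T-\zeta$ lies in $H^1_0(\Omega)$ and $\nabla z=-\brho$. Since $e_\T=\Pi z+\Pi\zeta$, Lemma \ref{frac}(a),(b) gives $\norm{e_\T}_{B_2}\lesssim\eta_\T$.

Choose $\bpsi\in H^1(\Omega)^d$ with $\dv\bpsi=\gamma e$ and $\norm\bpsi_1\lesssim\norm e$, for instance the gradient of a Newtonian potential. Lemma \ref{interp} yields $\norm{I\bpsi-\Pi\bpsi}_T\lesssim h_T\norm{\nabla\bpsi}_{N^2(T)}$. Hence $\norm{I\bpsi}_{B_2}\lesssim\eta_\T$, again by Lemma \ref{frac}(a),(b).

By \eqref{discrete} and \eqref{refprop},
\[
\dv(\bp_\T-\hat\bp_\T)=\Pi(\gamma e)=\dv I\bpsi,\qquad(\bA^{-1}(\bp_\T-\hat\bp_\T),\bq)=(e_\T\bA^{-1}\bb,\bq)\quad\text{for }\bq\in Z(\T).
\]
Consequently,
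\[
X_\T-\hat X_\T=(I\bpsi+G\br,\,-e_\T),\qquad\br:=\bA^{-1}(e_\T\bb-I\bpsi),\qquad\norm\br_{B_2}\lesssim\eta_\T .
\]
Split $G=G'+G''$ by Lemma \ref{tame} with tolerance $\varepsilon_1\in(0,1)$. Since $G=\Pi G$, we have $X_\T-\hat X_\T=Y'+Y''$, where $Y'=(I\bpsi+\Pi G'\br,-e_\T)$ and $Y''=(\Pi G''\br,0)$ belong to $\YY(\T)$. Apply Lemma \ref{frac}(b),(c) with $t=2$ to $Y'$, and \eqref{stab} to $Y''$. The left-hand side of \eqref{lotest} is then at most
\[
C\big((1+C_{\varepsilon_1})h_\varepsilon^{1/4}+\varepsilon_1\big)\eta_\T .
\]
Choose first $\varepsilon_1$ and then $h_\varepsilon$ to obtain \eqref{lotest}.

Finally, let $f=0$, so that $X=\hat X_\T=0$. If all elements satisfy $h_T\le h_\varepsilon$, then \eqref{lotest} reads $\eta_\T\le\varepsilon\eta_\T$. Theorem \ref{rel} gives $X_\T=0$, so the square system \eqref{discrete} is nonsingular.
\end{proof}

The last lemma of this section is a version of the estimator concentration of \cite{DS}. For instance optimality it is essential that $\cR$ is an arbitrary set of elements and that the bound involves only its cardinality.

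\begin{lemma}[Estimator concentration]\label{conc}
There is a constant $C_0$, and for each $\varepsilon\in(0,1)$ a constant $K_\varepsilon$, with the following property. For every $\T\in\TT$, every solution $X_\T$ of \eqref{discrete} and every nonempty $\cR\subset\T$, there is $\cS\subset\T$ such that
\[
\#\cS\le K_\varepsilon\,\#\cR,\qquad\eta_\T(X_\T;\T\setminus\cS)\le\varepsilon\,\eta_\T+C_0\,E_\T(\T\setminus\cR).
\]
\end{lemma}

\begin{proof}
Let $t=t_0$, $a=1/t-1/2>0$ and $m=\#\cR$. In \eqref{refdata}, write $\br_i=\br_i'+\br_i''$, where $\br_i'$ is the restriction to $N^2(\cR)$. Then
\[
\norm{\br_i''}\lesssim E_\T(\T\setminus\cR),\qquad\norm{\br_i'}\lesssim\cE(\T),\qquad\norm{\br_i'}_{B_t}\lesssim m^a\,\cE(\T).
\]
The last bound follows from Lemma \ref{frac}(a) and H\"older's inequality. Split $G=G'+G''$ with tolerance $\varepsilon_1\in(0,1)$. Then $\hat X_\T=\Pi X+Y'+Y''$ with
\[
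Y'=(\br_1'+\Pi G'\br_2',\,0),\qquad Y''=(\br_1''+G\br_2''+\Pi G''\br_2',\,0).
\]
By \eqref{stab} and Lemma \ref{frac}(b),(c),
\[
\eta_\T^0(Y'')\lesssim E_\T(\T\setminus\cR)+\varepsilon_1\cE(\T),\qquad
\Big(\sum_T\eta^0_\T(Y';T)^t\Big)^{1/t}\lesssim(1+C_{\varepsilon_1})\,m^a\,\cE(\T).
\]

If the $n$ largest entries of a sequence are removed, the rest has $\ell^2$ norm at most $n^{-a}$ times the $\ell^t$ norm of the whole sequence. For an integer $K\ge1$, let $\cS_1$ consist of the $Km$ elements with the largest $\eta^0_\T(Y';T)$, or of all elements if there are fewer. Put
\[
\cS=\cR\cup\cS_1\cup\{T\in\T:h_T>h_{\varepsilon/2}\}.
\]
By (R1), the cardinality of the third set is bounded in terms of $\varepsilon$. We have $\eta_\T(\Pi X;\T\setminus\cS)\le E_\T(\T\setminus\cR)$. Together with Lemma \ref{lot}, this gives
\[
\eta_\T(X_\T;\T\setminus\cS)\le\tfrac\varepsilon2\eta_\T+C_0E_\T(\T\setminus\cR)+C\big(\varepsilon_1+(1+C_{\varepsilon_1})K^{-a}\big)\cE(\T),
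\]
where $C_0$ and $C$ are independent of $\varepsilon$, $\varepsilon_1$ and $K$. Since $\cE(\T)\lesssim\eta_\T$, choosing first $\varepsilon_1$ and then $K$ makes the last term at most $\varepsilon\eta_\T/2$.
\end{proof}

\section{Convergence analysis}
In this section $(\T_\ell)$ is generated by the algorithm of Subsection 2.1, with arbitrary $\T_0$ and arbitrary $0<\theta\le\theta'<1$.

\subsection{Linear convergence}
Let $h_*$ be the value $h_\varepsilon$ of Lemma \ref{lot} for $\varepsilon=\sqrt\theta/2$. Let $n_0<\infty$ be the number of simplices in the bisection forest with $h_T>h_*$. Call a level $\ell$ \emph{exceptional} if $\M_\ell$ contains such a simplex, and \emph{regular} otherwise. The algorithm does not use $h_*$ or $n_0$.

\begin{theorem}[Linear convergence]\label{lin}
There are at most $n_0$ exceptional levels. On every regular level, \eqref{discrete} is uniquely solvable and
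\begin{equation}\label{regular}
\norm{X-X_\ell}+\osc_\ell(X_\ell)\approx\eta_\ell\approx\cE_\ell .
\end{equation}
Moreover, there are $C_{\rm lin}>0$ and $\rho\in(0,1)$, independent of $f$, such that
\[
\cE_{j+n}\le C_{\rm lin}\,\rho^n\,\cE_j\qquad\text{for all }j,n\ge0 .
\]
\end{theorem}

\begin{proof}
A marked simplex belongs to no later mesh, so at most $n_0$ levels are exceptional. If \eqref{discrete} is singular, Lemma \ref{lot} shows that the marked element has $h_T>h_*$, and the level is exceptional. On a regular level, \eqref{mark}, \eqref{stab} and \eqref{lotest} give
\[
\sqrt\theta\,\eta_\ell\le\eta_\ell(X_\ell;\M_\ell)\le\eta_\ell(\hat X_\ell;\M_\ell)+\tfrac12\sqrt\theta\,\eta_\ell .
\]
With Theorem \ref{rel} and \eqref{refbest}, it follows that
\begin{equation}\label{transfer}
\cE_\ell\lesssim\eta_\ell\lesssim\eta_\ell(\hat X_\ell;\M_\ell)\lesssim\cE_\ell .
\end{equation}
Together with Theorem \ref{rel} and Lemma \ref{eff}, this proves \eqref{regular}.

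Now let $\ell\ge j$ be any level. By \eqref{red} and \eqref{refbest}, both $\eta_{\ell+1}(\hat X_\ell)$ and $\eta_{\ell+1}(\hat X_{\ell+1})$ are $\lesssim\cE_j$. So \eqref{red} and \eqref{stab} yield
\begin{align*}
(1-2^{-1/d})\,\eta_\ell(\hat X_\ell;\M_\ell)^2&\le\eta_\ell(\hat X_\ell)^2-\eta_{\ell+1}(\hat X_\ell)^2\\
&\le\eta_\ell(\hat X_\ell)^2-\eta_{\ell+1}(\hat X_{\ell+1})^2+C\cE_j\norm{\hat X_{\ell+1}-\hat X_\ell}.
\end{align*}
Sum over $j\le\ell<j+n$ with $n>n_0$. By Lemma \ref{qo} and the Cauchy--Schwarz inequality, the right-hand sides add up to at most $Cn^{3/4}\cE_j^2$. At least $n-n_0$ of these levels are regular, and on them \eqref{transfer} bounds the left-hand side from below by a multiple of $\cE_{j+n}^2$. Hence
\[
(n-n_0)\,\cE_{j+n}^2\lesssim n^{3/4}\,\cE_j^2 .
\]
For a fixed large $n$, this gives $\cE_{j+n}\le\cE_j/2$ for all $j$. Iteration and the monotonicity of $\cE_\ell$ complete the proof.
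\end{proof}

That sublinear growth in the quasi-orthogonality suffices for linear convergence was observed by Feischl \cite{Fei}.

\subsection{Instance optimality}
The usual comparison argument \cite{St07} bounds each $\#\M_j$ by the size of an entire competing mesh, and then sums a geometric series. That summation is why it yields only rates. The proof below charges $\M_j$ only to those bisections of the competing mesh that the algorithm itself performs within the next few levels. Each bisection is then charged a bounded number of times.

\begin{theorem}[Instance optimality]\label{main}
There are an integer $C_1\ge1$ and a constant $C_2$, both independent of $f$, such that for all $\ell\ge0$ and all $\T\in\TT$,
\[
C_1(\#\T-\#\T_0)\le\#\T_\ell-\#\T_0\quad\Longrightarrow\quad\cE(\T_\ell)\le C_2\,\cE(\T).
\]
For such $\T$ and every regular level $\ell$, hence for all but at most $n_0$ levels,
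\[
\norm{\bp-\bp_\ell}+\norm{u-u_\ell}+\eta_\ell\lesssim\min_{Y\in\YY(\T)}\big(\norm{X-Y}+\osc_\T(Y)\big).
\]
\end{theorem}

\begin{proof}
Let $\delta>0$ be a small number, to be fixed in Step 1. By Theorem \ref{lin}, choose $n\ge1$ with $\cE_{j+n}\le\delta\cE_j$ for all $j$. Suppose that $\T\in\TT$ satisfies
\begin{equation}\label{better}
\cE(\T)<\delta\,\cE_\ell .
\end{equation}
For $0\le j\le\ell$, let
\[
\cR_j=\T_j\setminus\big(\T_{j+n}\cup(\T_j\oplus\T)\big).
\]

{\em Step 1. $\#\M_j\lesssim\#\cR_j$.} Monotonicity gives $\cE_j>0$ and $\cE(\T_j\oplus\T)\le\cE(\T)<\delta\cE_j$. Lemma \ref{two}, applied to the refinements $\T_{j+n}$ and $\T_j\oplus\T$ of $\T_j$, yields
\begin{equation}\label{small}
E_j(\T_j\setminus N(\cR_j))\le C\delta\,\cE_j ,
\end{equation}
with $C$ independent of $\delta$ and $n$. Since $E_j(\T_j)\ge\cE_j$, the set $\cR_j$ is nonempty if $C\delta<1$. This settles the levels with a singular system, where $\#\M_j=1$.

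On any other level, apply Lemma \ref{conc} with $\cR=N(\cR_j)$ and $\varepsilon=\frac12\sqrt{1-\theta'}$. By \eqref{small} and Theorem \ref{rel}, there is $\cS\subset\T_j$ with $\#\cS\lesssim\#\cR_j$ and
\[
\eta_j(X_j;\T_j\setminus\cS)\le\big(\tfrac12\sqrt{1-\theta'}+C'\delta\big)\eta_j ,
\]
where $C'$ is also independent of $\delta$ and $n$. Fix $\delta$ such that $C\delta<1$ and $C'\delta\le\frac12\sqrt{1-\theta'}$. Then $\theta'\eta_j^2\le\eta_j(X_j;\cS)^2$, and \eqref{mark} gives $\#\M_j\le C_{\rm mark}\#\cS\lesssim\#\cR_j$.

{\em Step 2. Counting.} Let $T\in\cR_j$. Since $T\notin\T_j\oplus\T$, (R2) shows that $T$ is bisected in passing from $\T_0$ to $\T$. By (R1) there are exactly $\#\T-\#\T_0$ such simplices. Since $T\in\T_j\setminus\T_{j+n}$, the unique level $i$ with $T\in\T_i\setminus\T_{i+1}$ satisfies $j\le i<j+n$. So a given simplex belongs to $\cR_j$ for at most $n$ values of $j$. With (R3) and Step 1,
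\[
\#\T_{\ell+1}-\#\T_0\lesssim\sum_{j=0}^\ell\#\M_j\lesssim\sum_{j=0}^\ell\#\cR_j\le n\,(\#\T-\#\T_0).
\]
Thus \eqref{better} implies $\#\T_{\ell+1}-\#\T_0\le C_1(\#\T-\#\T_0)$, with an integer $C_1$ independent of $\ell$, $\T$ and $f$.

Since $\cE_\ell>0$, the set $\M_\ell$ is nonempty and $\#\T_\ell<\#\T_{\ell+1}$. So \eqref{better} is incompatible with $C_1(\#\T-\#\T_0)\le\#\T_\ell-\#\T_0$. This proves the first assertion with $C_2=1/\delta$. The second follows from \eqref{regular} and Lemma \ref{eff}.
\end{proof}

\begin{corollary}[Quasi-optimality]\label{rates}
For every $s>0$,
\[
\sup_{\ell\ge0}\,(1+\#\T_\ell-\#\T_0)^s\,\cE_\ell\le C_2C_1^s\,\sup_{m\ge0}\ (1+m)^s\min_{\#\T-\#\T_0\le m}\cE(\T).
\]
\end{corollary}

\begin{proof}
Apply Theorem \ref{main} to the best mesh for $m=\lfloor(\#\T_\ell-\#\T_0)/C_1\rfloor$, and note that $1+\#\T_\ell-\#\T_0\le C_1(1+m)$.
\end{proof}

The exceptional levels need not be identified in a computation. It suffices to keep the solution with the smallest estimator.

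\begin{corollary}[Best iterate]\label{best}
For $\ell\ge n_0$, let $i\le\ell$ minimize $\eta_i$ among the levels with a nonsingular system. There is $C_3$, independent of $f$ and $\ell$, such that $\norm{X-X_i}\lesssim\eta_i\lesssim\cE(\T)$ for all $\T\in\TT$ with $C_3(\#\T-\#\T_0)\le\#\T_\ell-\#\T_0$.
\end{corollary}

\begin{proof}
One of the levels $\ell-n_0,\dots,\ell$ is regular; call it $j$. For every $m$, (R3) and the bounds $\sum_{r<m}\#\M_r\le\#\T_m-\#\T_0$ and $\#\M_m\le\#\T_m$ give $\#\T_{m+1}\lesssim\#\T_m$. Hence $\#\T_\ell-\#\T_0\le C(1+\#\T_j-\#\T_0)$.

Put $C_3=C(C_1+1)$. If $\T\ne\T_0$, the hypothesis implies $C_1(\#\T-\#\T_0)\le\#\T_j-\#\T_0$, and for $\T=\T_0$ this inequality is trivial. Theorems \ref{rel}, \ref{lin} and \ref{main} now give $\norm{X-X_i}\lesssim\eta_i\le\eta_j\lesssim\cE(\T)$.
\end{proof}

\section{Examples}
The first example applies the theory to the algorithm of \cite{DNP}. The other two show that the remaining restrictions in Theorem \ref{main} are necessary.

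\begin{example}[Separate marking]
Take $d=2$, $RT_0$ elements, piecewise constant coefficients and $\sigma=1$. Then $\curl\bg(X_\T)=0$, $\nabla u_\T=0$ and $f-\gamma u_\T-\dv\bp_\T=f-\Pi f$ on each element. So $\eta_\T(X_\T;T)^2$ is equivalent to the sum of the volume indicator of \cite{DNP} on $T$ and the edge indicators on $\partial T$.

Denote the total edge and volume estimators by $\eta_{\rm e}$ and $\mu$. If $\mu^2\le\kappa\eta_{\rm e}^2$, that algorithm marks a minimal set of edges carrying $\theta_A\eta_{\rm e}^2$. Otherwise it marks a minimal set of triangles carrying $\theta_B\mu^2$. Let $\theta_A,\theta_B\in(0,1)$ and $\kappa>0$ be arbitrary.

In the first case, let $\M_\ell$ be the set of triangles adjacent to a marked edge. Since $\eta_{\rm e}^2\approx\eta_\ell^2$, the first condition in \eqref{mark} holds with some $\theta>0$. If $\theta'$ is close enough to $1$ and $\cS$ carries $\theta'\eta_\ell^2$, then the edges of $\cS$ carry at least $\theta_A\eta_{\rm e}^2$. Hence $\#\M_\ell\le6\,\#\cS$. The marked edges are bisected by two refinement steps, each marking at most $2\,\#\M_\ell$ triangles, so the bound in (R3) persists. In the second case $\mu^2\approx\eta_\ell^2$, and the same argument applies. All results of Section 4 therefore hold for this algorithm, supplemented by the rule for singular systems.

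Here Lemma \ref{eff}, \eqref{Eloc} and \eqref{divloc} show that
\[
\cE(\T)\approx\norm{X-\Pi X}+\norm{h(f-\Pi f)}+\norm{h\dv\bp}.
\]
The class $\mathcal A_s$ of \cite{DNP} requires $\norm{X-X_\T}+\norm{hf}=O(m^{-s})$ on suitable meshes with $O(m)$ elements. For $f\ne0$ this forces $s\le1/2$, because $\norm f_{L^1(\Omega)}\le(\#\T)^{1/2}\norm{hf}$. The overlay with a uniform mesh of $O(m)$ elements makes $\norm{h\dv\bp}=O(m^{-1/2})$. So Corollary \ref{rates} contains the rate $s$ of \cite{DNP}.
\end{example}

\begin{example}[Exceptional levels occur]
Split the unit square into two triangles, and take $RT_0$ elements, $\bA=I$, $\bb=0$ and $\gamma=-\lambda$. Let $\lambda$ be an eigenvalue of the discrete mixed Laplacian on this mesh. In the standard basis, normalized by edge fluxes, the matrices have rational entries, so $\lambda$ is algebraic. The Dirichlet eigenvalues $\pi^2(i^2+j^2)$ are transcendental. Hence $\mathcal L$ is injective, while \eqref{discrete} is singular on $\T_0$.
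\end{example}

\begin{example}[The value $\theta=1$ fails]
Consider $-\Delta u=1$ on the L-shaped domain, with $RT_0$ elements, $\sigma=0$ and an initial mesh that satisfies the matching condition. Since $\dv\bg(X_\T)=1$, every indicator is positive. So $\theta=1$ produces uniform refinement. The classical corner singularity $|\nabla u|\approx r^{-1/3}$ \cite{Gr} then limits $\cE_\ell$ to the order $(\#\T_\ell)^{-1/3}$, whereas graded bisection meshes attain the order $(\#\T)^{-1/2}$ \cite{GM}.
\end{example}

\subsection*{Observations}
In three situations the exceptional levels can be located or ignored.
\begin{itemize}
\item If $h_T\le h_*$ on $\T_0$, then $n_0=0$.
\item Suppose that a largest element is added to $\M_\ell$ whenever $\eta_\ell>0$, in the spirit of \cite{BHP}. Then \eqref{mark} holds with $C_{\rm mark}+1$, and all levels $\ell\ge n_0$ are regular.
\item Suppose that the problems \eqref{discrete} are uniformly stable in $H(\dv,\Omega)\times L^2(\Omega)$. By \eqref{mixed} and \eqref{refprop}, $X_\T-\hat X_\T$ solves the discrete system with right-hand sides $(\bg(X-\hat X_\T),\bq)$ and $(\gamma(u-\Pi u),v)$. Then \eqref{refbest} and \eqref{stab} give $\eta_\T\lesssim\cE(\T)$, so \eqref{regular} and the error bound of Theorem \ref{main} hold on every level.
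\end{itemize}

\section{Conclusions}
Bulk marking makes the adaptive mixed method for \eqref{pde} instance optimal, for every bulk parameter below one and from every initial mesh. Discrete instability can affect only a bounded number of levels, and it does not disturb the optimality of the meshes. The analysis assumes exact solves and counts elements rather than arithmetic operations. The constants are not explicit, and they may deteriorate as $\theta\to0$, as $\theta'\to1$, or as $\mathcal L$ approaches a singular operator.

\section*{Appendix I. Order of the constants}
All constants may depend on $\Omega$, $\T_0$, the coefficients and $k$. None depends on $f$. They are fixed in the following order.
\begin{center}
\begin{tabular}{|l|l|l|}
\hline
Constant & Further dependence & Introduced in\\ \hline
$C_\varepsilon$, $h_\varepsilon$, $K_\varepsilon$ & $\varepsilon$ & Lemmas \ref{tame}, \ref{lot}, \ref{conc}\\
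$C_0$ & none & Lemma \ref{conc}\\
$h_*$, $n_0$, $C_{\rm lin}$, $\rho$ & $\theta$ & Subsection 4.1\\
$\delta$, $C_2=1/\delta$ & $\theta'$ & Theorem \ref{main}\\
$n$ & $\theta$, $\theta'$ & Theorem \ref{main}\\
$C_1$, $C_3$ & $\theta$, $\theta'$, $C_{\rm mark}$, the constant in (R3) & Theorem \ref{main}, Corollary \ref{best}\\ \hline
\end{tabular}
\end{center}

\end{document}
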